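# Sharp regularity of the entropy of random walks on hyperbolic and acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gouëzel proved that the entropy of an admissible, finitely supported random walk on a hyperbolic group is an analytic function of the measure. We replace finite support by an exponential moment condition whose exponent is optimal. We then show that on any acylindrically hyperbolic group the entropy is $C^\infty$, and in fact Gevrey of order 2, at every non-elementary measure with an exponential moment. The order 2 is optimal, already for a measure with six atoms on a free group.

## 1. Introduction

Let $\mu$ be a probability measure on a countable group $\Gamma$, and let $Z_n=g_1\cdots g_n$ be the associated random walk. Its entropy is $h(\mu)=\lim H(\mu^{*n})/n$, where $H$ is Shannon entropy. Its escape rate for a length function $|\cdot|$ is $\ell(\mu)=\lim \mathbb E|Z_n|/n$. The measure is *admissible* if its support generates $\Gamma$ as a semigroup. Let $\mathcal P(\alpha)$ be the Banach space of functions $\lambda:\Gamma\to\mathbb C$ with $\sum|\lambda(g)|e^{\alpha|g|}<\infty$.

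### Previous results

After work of Ledrappier [Le] and Mathieu [Ma], Gouëzel [G17, Theorem 1.1] proved the following. On a non-elementary hyperbolic group with a word metric, $h$ and $\ell$ are analytic on the admissible measures supported in a given finite set. For $\ell$ he also treats admissible measures in any $\mathcal P(\alpha)$, $\alpha>0$. He leaves two extensions open:

* analyticity of $h$ under an exponential moment of high enough order (Remark 1.6);
* analyticity of $h$ and $\ell$ at non-elementary measures that are not admissible (Remark 1.4).

To my knowledge, outside Gouëzel's setting and free products (see [GL]), the known results on $h$ stop at the first derivative. Mathieu and Sisto [MS] prove Lipschitz continuity and differentiability on acylindrically hyperbolic groups, under assumptions that include tail bounds. Choi [Ch] proves continuity without moment conditions. Choi also proves that $\ell$ is $C^1$ in great generality, with higher regularity for special metrics, which do not include general word metrics on hyperbolic groups.

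### New results

Write $G(g)=\sum_{n\ge0}\mu^{*n}(g)$ for the Green function of $\mu$.

**Theorem A.** *Let $\Gamma$ be a non-elementary hyperbolic group with a word metric, let $\mu$ be admissible, and let $\varepsilon>0$. Let $\mathcal B$ be the Banach space of functions $\lambda:\Gamma\to\mathbb C$ with*
$$\|\lambda\|=\sum_g|\lambda(g)|\,\frac{e^{\varepsilon|g|}}{G(g)}<\infty .$$
*If $\mu\in\mathcal B$, then there is a holomorphic function on a ball around $\mu$ in $\mathcal B$ that equals $h(\lambda)$ at every probability measure $\lambda$ in that ball.*

Put $\alpha(\mu)=\limsup_{|g|\to\infty}-|g|^{-1}\log G(g)$. This is finite, and it is at most $\log(1/p)$ if $\mu\ge p$ on the generators. For $\alpha>\alpha(\mu)$, the space $\mathcal P(\alpha)$ embeds continuously in $\mathcal B$ when $\varepsilon$ is small. Together with Gouëzel's result for $\ell$, this gives:

**Corollary.** *If $\mu$ is admissible and $\mu\in\mathcal P(\alpha)$ for some $\alpha>\alpha(\mu)$, then $h$ and $\ell$ are analytic near $\mu$ in $\mathcal P(\alpha)$.*

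This contains [G17, Theorem 1.1], covers all admissible measures with superexponential tails, and settles the first question above.

Next let $\Gamma$ act by isometries on a geodesic hyperbolic space $X$ with basepoint $o$. The action is *acylindrical* if for each $D$ there are $R,N$ such that, whenever $d(p,q)\ge R$, at most $N$ elements move both $p$ and $q$ by at most $D$. A measure is *non-elementary* if the semigroup generated by its support contains two independent loxodromic elements. We perturb $\mu$ by
$$\mu_f=(1+f)\mu,\qquad f\in E_\mu=\Big\{f\in\ell^\infty(\operatorname{supp}\mu,\mathbb R):\sum_g\mu(g)f(g)=0\Big\}.$$

**Theorem B.** *Let a countable group $\Gamma$ act acylindrically on $X$. Let $\mu$ be non-elementary, with $\sum\mu(g)e^{\alpha d(o,go)}<\infty$ for some $\alpha>0$ and $\sum\mu(g)\log^2\mu(g)<\infty$. Then $f\mapsto h(\mu_f)$ is $C^\infty$ on a ball around $0$ in $E_\mu$. There is $C$ such that, on this ball and for all $k$, its $k$-th derivative has norm at most $C^{k+1}(k!)^2$.*

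A function with local derivative bounds $C^{k+1}(k!)^s$ is called *Gevrey of order $s$*. Order 1 means analytic.

If $\Gamma$ is finitely generated, both moment conditions follow from any exponential moment in a word metric. In particular, let $F$ be a finite set generating an acylindrically hyperbolic group as a semigroup. Then $h$ is $C^\infty$ on the open simplex of measures with support $F$. Examples include non-elementary relatively hyperbolic groups, mapping class groups of closed hyperbolic surfaces, and $\mathrm{Out}(F_n)$ for $n\ge2$; see [Os].

Both theorems are sharp.

**Theorem C.**

1. *Let $\mu$ be the simple random walk on $F_2$, for which $\alpha(\mu)=\log3$. For each $0<\alpha<\log 3$ there is an analytic curve $t\mapsto\mu_t\in\mathcal P(\alpha)$ of symmetric admissible probability measures, with $\mu_0=\mu$, such that $h(\mu_t)$ is not analytic at $0$.*
2. *There is a six-element set $F$ generating $F_4$ as a group such that, on the open simplex of measures with support $F$, the function $h$ is not Gevrey of any order $s<2$.*

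So the second question has a negative answer for $h$. For $\ell$, with the support fixed, an adaptation of Gouëzel's proof gives a positive answer.

**Proposition D.** *Let $\Gamma$ be hyperbolic with a word metric, and let $\mu$ be non-elementary with an exponential moment. Then $f\mapsto\ell(\mu_f)$ is analytic near $0$ in $E_\mu$.*

I do not decide the endpoint $\alpha=\alpha(\mu)$. Nor do I decide whether $h$ can fail to be analytic at an admissible, finitely supported measure on an acylindrically hyperbolic group.

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line. We use three known results. In the first two, $\lambda$ is a probability measure with $H(\lambda)<\infty$.

* **(K1)** [BHM] If the walk is transient and $F_\lambda(g)$ is the probability that it ever visits $g$, then $h(\lambda)=\lim n^{-1}\mathbb E[-\log F_\lambda(Z_n)]$.
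* **(K2)** [De, KV] We have $h(\lambda)=H(\lambda)-H(Z_1\mid\mathcal I)$, where $\mathcal I$ is the $\sigma$-field of events invariant under $(Z_n)\mapsto(Z_{n+1})$.
* **(K3)** [MT; G22, Theorem 1.1] A non-elementary walk on a hyperbolic space has positive escape rate.

For a transient walk, optional stopping applied to $F(Z_n^{-1}g)$ gives
$$F(e)=1,\quad \lambda*F=F\text{ off }e,\quad F\to0\text{ at infinity}\quad\Longrightarrow\quad F=F_\lambda.\tag{1}$$
We also use that a uniformly bounded pointwise limit of holomorphic functions on a ball of a Banach space is holomorphic.

Let $(v|w)_y$ be the Gromov product. We take hyperbolicity in the form $(u|w)_y\ge\min\{(u|v)_y,(v|w)_y\}-\delta$. The triangle inequality gives
$$(v|w)_y\ge d(y,v)-d(v,w).\tag{2}$$

**Lemma 1.**

(a) *(Frink's chain inequality.) If $a>0$, $e^{2a\delta}\le2$ and $n\ge1$, then*
$$e^{-a(v_0|v_n)_y}\le2\sum_{i<n}e^{-a(v_i|v_{i+1})_y}.$$

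(b) *Let $\gamma$ be a geodesic from $o$ to $x$, and put $\pi(v)=(v|x)_o$. Then $\pi$ is 1-Lipschitz, $0\le\pi\le d(o,x)$, and $\pi(\gamma(r))=r$. Suppose $\pi(v)\le r\le\pi(w)$, and either $\pi(w)>\pi(v)+\delta$ or $w=x$. Then $(v|w)_{\gamma(r)}\le3\delta$.*

*Proof.* (a) Let $T$ be the sum. Choose an edge such that the edges before it, and the edges after it, each contribute at most $T/2$. This cuts the chain into at most three nonempty pieces. By induction on $n$, the endpoints of each piece satisfy $e^{-a(\cdot|\cdot)_y}\le T$. Now apply hyperbolicity twice.

(b) The first assertions are immediate. Put $q=\gamma(r)$. Then
$$(v|w)_q=r+(v|w)_o-(v|q)_o-(w|q)_o .$$
Hyperbolicity gives $(v|q)_o\ge\pi(v)-\delta$ and $(w|q)_o\ge r-\delta$. Under either hypothesis on $w$ we have $(v|w)_o\le\pi(v)+\delta$. ∎

## 3. Proof of Theorem A

We construct $\log F_\lambda$ for complex $\lambda$ by a fixed point argument in the space of Lipschitz functions on $\Gamma$. The linear estimate it needs is Proposition 4.

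Let $S$ be the finite symmetric generating set, and put $G(u,v)=G(u^{-1}v)$. Constants depend only on $\Gamma,S,\mu,\varepsilon$.

Since $\Gamma$ is non-amenable, convolution by $\mu$ has spectral radius less than $1$ on $\ell^2(\Gamma)$. Hence $\mu^{*n}(g)\le Ce^{-cn}$. As $G$ is bounded, $\mu$ has an exponential moment, so also $\mu^{*n}(g)\le C^ne^{-\varepsilon|g|}$. These bounds, admissibility and the Markov property give
$$ce^{-C|g|}\le G(g)\le Ce^{-c|g|},\qquad G(u,v)G(v,w)\le G(e)G(u,w).\tag{3}$$

### 3.1 Bridges

The *bridge* from $u$ to $x$ is the random finite path from $u$ to $x$ whose probability is the product of its $\mu$-weights divided by $G(u,x)$. It is a Markov chain that can die only at $x$. Its transition kernel and its expected number of visits to $y$ are
$$P^x(u,v)=\mu(u^{-1}v)\frac{G(v,x)}{G(u,x)},\qquad G^x(u,y)=\frac{G(u,y)G(y,x)}{G(u,x)}.$$
It visits $y$ with probability $G^x(u,y)/G(e)$. By (3) and the hypothesis $\mu\in\mathcal B$,
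$$\sum_vP^x(u,v)e^{\varepsilon d(u,v)}\le C.\tag{4}$$

**Lemma 2.** *We have $\sum_yG^x(u,y)\le C(1+d(u,x))$. For every ball $B$ of radius $n$, we have $\sum_{y\in B}G^x(u,y)\le C(1+n)$.*

*Proof.* Let $T$ be the number of steps of the bridge. For a small fixed $t>0$,
$$\mathbb Ee^{tT}=G(u,x)^{-1}\sum_ne^{tn}\mu^{*n}(u^{-1}x)\le Ce^{Cd(u,x)}.$$
Jensen's inequality gives the first claim. Now condition on the path up to its first visit to $B$ and on the path after its last visit. The piece in between is a bridge between two points of $B$, so the first claim implies the second. ∎

The next inequality is due to Ancona [An] for finite support, and to Gouëzel [G15] for superexponential tails. Summing a visual distance along the path is in the spirit of [GGPY].

**Lemma 3.** *If $(u|x)_y\le3\delta$, the bridge from $u$ to $x$ visits $y$ with probability at least a constant $c_0>0$. Equivalently, $G(u,x)\le CG(u,y)G(y,x)$.*

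*Proof.* Fix $a\le\varepsilon$ as in Lemma 1(a), and let $\rho>3\delta$. If the bridge $v_0,\dots,v_T$ avoids $B(y,\rho)$, then $T\ge1$, and Lemma 1(a) and (2) give
$$e^{-3a\delta}\le2\sum_{i<T}e^{-ad(y,v_i)}e^{ad(v_i,v_{i+1})}.$$
Take expectations, using (4) and Lemma 2:
$$\mathbb P(\text{avoid }B(y,\rho))\le C\sum_{d(y,v)>\rho}G^x(u,v)e^{-ad(y,v)}\le C\sum_{n>\rho}(1+n)e^{-an}.$$
Fix $\rho$ so that this is at most $1/2$. Then $\sum_{v\in B(y,\rho)}G^x(u,v)\ge1/2$. By (3), each term is at most $CG^x(u,y)$. ∎

**Proposition 4.** *There is $\kappa\in(0,\varepsilon/4]$ such that, for all $x,u\in\Gamma$ and $s\in S$,*
$$\sum_y|G^x(us,y)-G^x(u,y)|\,e^{\kappa d(u,y)}\le C.$$

*Proof.* By translation, take $u=e$. Let $\gamma$ be a geodesic from $e$ to $x$, and put $\pi(v)=(v|x)_e$. For an integer $0\le k\le|x|$, let $\sigma_k$ be the first time at which $\pi\ge k$. Let $\Lambda_k(v,\cdot)$ be the law at time $\sigma_k$ of the bridge from $v$ to $x$.

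*Step 1: a common component.* We claim that there is an integer $L>\delta$ such that, if $\pi(v)\le k$ and $k+L\le|x|$,
$$\Lambda_{k+L}(v,\cdot)\ge\tfrac12c_0\,\Lambda_{k+L}(\gamma(k),\cdot).\tag{5}$$
By Lemmas 1(b) and 3, the bridge from $v$ visits $y=\gamma(k)$ with probability at least $c_0$. Put $q=\gamma(k+L)$. If $\pi(w)\ge k+L$, the same lemmas and (3) give
$$G^x(w,y)\le C\,\frac{G(w,q)G(q,y)\,G(y,q)G(q,x)}{G(w,q)G(q,x)}\le Ce^{-cL}.$$
So for large $L$, a visit to $y$ after $\sigma_{k+L}$ has probability at most $c_0/2$. The strong Markov property gives (5).

*Step 2: overshoots.* Let $\pi(v)<k\le|x|$ and $t>\delta$. Consider a step from $v_1$ to $w$ with $\pi(v_1)<k$ and $\pi(w)\ge k+t$. Its length is at least $t$. By Lemma 1(b) and (2), its length is also at least $d(v_1,\gamma(k))-3\delta$. So (4) and Lemma 2 give
$$\Lambda_k(v,\{\pi\ge k+t\})\le Ce^{-\varepsilon t/2}\sum_{v_1}G^x(v,v_1)e^{-\varepsilon d(v_1,\gamma(k))/2}\le Ce^{-\varepsilon t/2}.\tag{6}$$

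*Step 3: coupling.* Fix an integer $0\le N\le|x|$. For integers $k\ge0$, put
$$\Delta(k)=\sup\{\|\Lambda_N(v,\cdot)-\Lambda_N(v',\cdot)\|_1:\pi(v),\pi(v')\le k\}.$$
Suppose $k+L<N$ and $\pi(v),\pi(v')\le k$. By (5), we can couple $V\sim\Lambda_{k+L}(v,\cdot)$ and $V'\sim\Lambda_{k+L}(v',\cdot)$ so that $\mathbb P(V=V')\ge c_0/2$.

The integer $J=\lceil\max(\pi(V),\pi(V'))\rceil-k$ is at least $L$, and it has uniform exponential tails by (6). Hence $\mathbb E[1_{V\ne V'}e^{\kappa_1J}]\le1$ for a constant $\kappa_1>0$. The strong Markov property gives
$$\|\Lambda_N(v,\cdot)-\Lambda_N(v',\cdot)\|_1\le\mathbb E[1_{V\ne V'}\Delta(k+J)].$$
The bound $\Delta(k)\le2e^{\kappa_1(k+L-N)}$ is trivial for $k+L\ge N$. It follows for all $k$ by downward induction. In particular,
$$\|\Lambda_N(e,\cdot)-\Lambda_N(s,\cdot)\|_1\le Ce^{-\kappa_1N}.\tag{7}$$

*Step 4: summing over a sphere.* Fix $n$. Put $N=\min(\lfloor\beta n\rfloor,|x|)$ and $q=\gamma(N)$, where $\beta>0$ is small. Let $v\in\{e,s\}$.

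If $\pi(y)\le N$, Lemmas 1(b) and 3 and (3) give $G^x(v,y)\le CG^q(v,y)$. Decomposing at the first visit, the bridge from $v$ to $q$ meets the sphere $\{|y|=n\}$ with probability at most
$$\max_{|y|=n}G(y,q)/G(v,q)\le Ce^{-c(n-N)+CN}.$$
Fix $\beta$ small enough. Lemma 2 then gives
$$\sum_{|y|=n,\ \pi(y)\le N}G^x(v,y)\le Ce^{-cn}.\tag{8}$$

If $N=|x|$, this sum covers the whole sphere. Otherwise, split the visits to the sphere at time $\sigma_N$. The visits before $\sigma_N$ are bounded by (8). The remaining visits to $y$ have expectation $\sum_w\Lambda_N(v,w)G^x(w,y)$. By (7) and Lemma 2, these expectations for $v=e$ and $v=s$ differ by at most $C(1+n)e^{-\kappa_1\beta n}$ in $\ell^1$ of the sphere.

In both cases $\sum_{|y|=n}|G^x(s,y)-G^x(e,y)|\le Ce^{-cn}$. Take $\kappa$ small and sum over $n$. ∎

### 3.2 A holomorphic Green distance

For small $\eta>0$, let $U=\{\lambda\in\mathcal B:\|\lambda-\mu\|<\eta^2\}$. A finite subset of $\operatorname{supp}\mu$ generates $\Gamma$ as a semigroup. So the probability measures in $U$ are admissible, hence transient. They have an exponential moment, hence finite entropy.

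**Proposition 5.** *For small $\eta$ there are holomorphic functions $\lambda\mapsto D_\lambda(g)$ on $U$, one for each $g\in\Gamma$, such that $D_\lambda=-\log F_\lambda$ when $\lambda$ is a probability measure. They satisfy $|D_\lambda(g)|\le C|g|$ and, for all $a,g,b\in\Gamma$,*
$$|D_\lambda(agb)-D_\lambda(ag)-D_\lambda(gb)+D_\lambda(g)|\le Ce^{\kappa(|a|+|b|-|g|)}.\tag{9}$$

*Proof.* Assume $\eta\le\varepsilon/4$. The constants below do not depend on $\eta$. For complex functions on $\Gamma$, put
$$\nabla\phi(u)=\max_{s\in S}|\phi(us)-\phi(u)|,\qquad[f]_u=\sup_y|f(y)|e^{-\kappa d(u,y)}.$$
If $|f_1(u)|\le C[f_2]_u$ for all $u$, then $[f_1]_u\le C[f_2]_u$ for all $u$, by the triangle inequality.

*The linear problem.* Fix $x$. Put $\mathcal L\phi(x)=0$ and
$$\mathcal L\phi(u)=\sum_vP^x(u,v)(\phi(u)-\phi(v))\quad(u\ne x).$$
For bounded $f$ with $f(x)=0$, put
$$\mathcal Rf(u)=\sum_y(G^x(u,y)-G^x(x,y))f(y).$$
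This converges by Lemma 2. We have $\mathcal Rf(x)=0$ and $\mathcal L\mathcal Rf=f$. Proposition 4 gives
$$[\nabla\mathcal Rf]_u\le C[f]_u.\tag{10}$$
The operator $\mathcal L$ is injective on Lipschitz functions vanishing at $x$. This follows from optional stopping at the first visit to $x$, which is justified by (4) and Lemma 2. So $\mathcal R\mathcal L\phi=\phi$ for such functions.

*The nonlinear problem.* Let $\mathcal K=\{\phi:\phi(x)=0,\ \sup\nabla\phi\le\eta\}$. Put $P^x_\lambda(u,v)=\lambda(u^{-1}v)G(v,x)/G(u,x)$. As in (4),
$$\sum_v|P^x_\lambda-P^x|(u,v)\,e^{\varepsilon d(u,v)}\le C\eta^2.$$
For $\phi\in\mathcal K$, define $\mathcal E\phi(x)=0$ and
$$\mathcal E\phi(u)=\sum_vP^x_\lambda(u,v)e^{\phi(v)-\phi(u)}-1\quad(u\neq x).$$
Let $\mathcal N=\mathcal E+\mathcal L$. Writing $z=\phi(v)-\phi(u)$, we have for $u\ne x$
$$\mathcal N\phi(u)=\sum_v(P^x_\lambda-P^x)(u,v)e^z+\sum_vP^x(u,v)(e^z-1-z).$$
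Here $|z|\le\eta\,d(u,v)$. Replacing $\phi$ by $\psi\in\mathcal K$ changes $z$ by at most $d(u,v)e^{\kappa d(u,v)}[\nabla(\phi-\psi)]_u$. Therefore
$$|\mathcal N\phi(u)|\le C\eta^2,\qquad|\mathcal N\phi(u)-\mathcal N\psi(u)|\le C\eta\,[\nabla(\phi-\psi)]_u.$$
By (10), for small $\eta$ the map $\mathcal R\mathcal N$ sends $\mathcal K$ into itself, and
$$[\nabla(\mathcal R\mathcal N\phi-\mathcal R\mathcal N\psi)]_u\le\tfrac12[\nabla(\phi-\psi)]_u.\tag{11}$$
Taking the supremum over $u$ shows that it is a contraction. Its fixed point $\phi^x$ is the unique solution in $\mathcal K$ of $\mathcal E\phi=0$. Each value $\phi^x(u)$ is holomorphic in $\lambda$, being a bounded limit of the values of the iterates of $0$.

By uniqueness, the construction commutes with left translations. So we may define
$$D_\lambda(u^{-1}x)=-\log\frac{G(u,x)}{G(e)}-\phi^x(u).$$
Then $|D_\lambda(g)|\le C|g|$. The equation $\mathcal E\phi^x=0$ says that $F=e^{-D_\lambda}$ satisfies $\lambda*F=F$ off $e$. For small $\eta$, (3) shows that $F$ tends to $0$ at infinity. If $\lambda$ is a probability measure, then $D_\lambda$ is real, and (1) gives $D_\lambda=-\log F_\lambda$.

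*Dependence on $x$.* Let $x'$ be a neighbour of $x$. Put
$$k(u)=\frac{G(u,x')}{G(u,x)}=\frac{G^x(u,x')}{G(x',x)}.$$
By (3), $c\le k\le C$. By Proposition 4, $\nabla k(u)\le Ce^{-\kappa d(u,x)}$. Hence
$$|k(v)/k(u)-1|\le C\,d(u,v)e^{\kappa d(u,v)}e^{-\kappa d(u,x)}.$$
Let $\psi=\phi^{x'}-\phi^{x'}(x)\in\mathcal K$. We have $P^{x'}_\lambda(u,v)=P^x_\lambda(u,v)k(v)/k(u)$. So the equation for $\phi^{x'}$ gives $|\mathcal E\psi(u)|\le Ce^{-\kappa d(u,x)}$ for $u\notin\{x,x'\}$. At those two points the same bound holds because $\mathcal E\psi$ is bounded. Thus $[\mathcal E\psi]_u\le Ce^{-\kappa d(u,x)}$.

Since $\psi=\mathcal R\mathcal L\psi$, we have
$$\phi^x-\psi=\mathcal R\mathcal N\phi^x-\mathcal R\mathcal N\psi+\mathcal R\mathcal E\psi.$$
Now (10) and (11) give $[\nabla(\phi^x-\phi^{x'})]_u\le Ce^{-\kappa d(u,x)}$. With the bound on $\nabla k$, this proves (9) for $a,b\in S$.

For general $a,b$, telescope along geodesic words for $a$ and $b$. This bounds the left side of (9) by $C\sum_{i<|a|,\,j<|b|}e^{-\kappa(|g|-i-j)}$, which gives (9). ∎

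### 3.3 Conclusion

For $\lambda\in U$ and $n\ge0$, put
$$b_n(\lambda)=\sum_{a,g,b}\lambda(a)\lambda^{*n}(g)\lambda(b)\big[D_\lambda(agb)-D_\lambda(ag)-D_\lambda(gb)+D_\lambda(g)\big].$$
This is holomorphic, and (9) gives $|b_n(\lambda)|\le C\sum_g|\lambda|^{*n}(g)e^{-\kappa|g|}$.

Choose $m$ such that convolution by $\mu^{*m}$ has norm at most $1/4$ on $\ell^2$. For small $\eta$, convolution by $|\lambda|^{*m}$ has norm at most $1/2$, so $|\lambda|^{*n}(g)\le C2^{-n/m}$. Splitting the sum at $|g|=\beta n$ gives
$$|b_n(\lambda)|\le C2^{-n/m}(|S|+1)^{\beta n}+Ce^{-\kappa\beta n}(1+C\eta^2)^n.$$
Choose $\beta$ small and then $\eta$ small. The right side then decays exponentially, so
$$\tilde h(\lambda)=\sum_g\lambda(g)D_\lambda(g)+\sum_{n\ge0}b_n(\lambda)$$
is holomorphic on $U$.

If $\lambda$ is a probability measure, put $a_n=\mathbb ED_\lambda(Z_n)$. Then $a_0=0$ and $b_n=a_{n+2}-2a_{n+1}+a_n$. Hence $a_{n+1}-a_n\to\tilde h(\lambda)$, and (K1) gives $\tilde h(\lambda)=h(\lambda)$. ∎

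## 4. Proof of Theorem B

In this section $|g|=d(o,go)$ and $\Sigma=\operatorname{supp}\mu$. We write $\mathbb P$ for the law of the $\mu$-walk, $\mathbb P_f$ for that of the $\mu_f$-walk, and $(\mathcal F_k)$ for the natural filtration.

Ancona's inequality can fail here [G15]. Instead we study the entropy of the first step given the exit point from a large ball, and show that it converges exponentially fast. We do this by comparing two walks conditioned to have the same exit point. Each has the law of the original walk, so estimates for a single walk suffice. This device is familiar from the Nishimori identities of statistical physics.

### 4.1 Linear progress

The following lemma is standard; compare [MS, MT, G22].

**Lemma 6.** *As $k\to\infty$, $k^{-1}\mathbb E(|xZ_k|-|x|)\to\ell(\mu)$ uniformly in $x\in\Gamma$. For every small $s>0$ there are $c,C$ such that $\mathbb Ee^{-s(|xZ_k|-|x|)}\le Ce^{-ck}$ for all $x,k$.*

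*Proof.* By (K3), $\ell>0$. Almost surely $|Z_k|/k\to\ell$ and $|g_k|/k\to0$, so $(Z_ko|Z_{k+1}o)_o\sim\ell k$. By Lemma 1(a), $Z_ko$ converges in $\partial X$. The law of the limit is stationary. It has no atoms, since the finite set of atoms of largest mass would be invariant under two independent loxodromic elements.

So, for an independent copy $Z'$,
$$\omega(t):=\mathbb P\big(\sup_k(Z_ko|Z_k'o)_o\ge t-\delta\big)\to0\quad\text{as }t\to\infty.$$
By hyperbolicity, $\mathbb P((y|Z_ko)_o\ge t)^2\le\omega(t)$ for all $y,k$. Since $(y|Z_ko)_o\le|Z_k|$, Cauchy–Schwarz gives $\mathbb E(y|Z_ko)_o\le t+Ck\,\omega(t)^{1/4}$. The first claim now follows from
$$|xZ_k|-|x|=|Z_k|-2(x^{-1}o|Z_ko)_o.$$

Fix $k_0$ with $\mathbb E(|xZ_{k_0}|-|x|)\ge1$ for all $x$. The exponential moment gives $\mathbb Ee^{-s(|xZ_{k_0}|-|x|)}\le1-s+Cs^2<1$ for small $s$. Iterate using the Markov property. ∎

Fix such an $s$. By Markov's inequality there is an integer $A$ such that, for all $x$ and all integers $t\ge1$,
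$$\mathbb P(|xZ_{At}|<|x|+t)\le Ce^{-t},\qquad\mathbb P(\exists k:|xZ_k|\le|x|-t)\le Ce^{-st}.\tag{12}$$

### 4.2 Constants

We make the following choices in order.

1. Choose $D$ such that, if $(v|w)_y\le3\delta$, every geodesic from $v$ to $w$ has a point within $D$ of $y$ at integer distance from $v$. This is possible because $d(y,[v,w])=(v|w)_y+O(\delta)$.

2. By acylindricity, choose an integer $R>\delta$ such that, if $d(p,q)\ge R-2D$, only finitely many elements move both $p$ and $q$ by at most $4D$. Put $M=200A(R+1)$.

3. Cut the steps of the walk into consecutive *blocks* of length $M$. Given a finite set $F_0\subset\Sigma$, call a block *tame* if all its steps lie in $F_0$. Put $U_i=0$ if block $i$ is tame. Otherwise let $U_i$ be the sum of $|g_k|$ over the block. Fix $F_0$ so large that $\mathbb EU_i\le1/2$.

4. For each product $w$ of at most $M$ elements of $F_0$, fix a geodesic $[o,wo]$. Let $V$ be the finite set of points on these geodesics at integer distance from $o$. Put $K=D+\max_{p\in V}d(o,p)$.

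5. Let $\Phi$ be the set of $g$ such that $d(p,gp')\le2D$ and $d(q,gq')\le2D$ for some $p,q,p',q'\in V$ with $d(p,q)\ge R-2D$. If $g$ and $g_0$ work for the same quadruple, then $gg_0^{-1}$ moves $p$ and $q$ by at most $4D$. So $\Phi$ is finite.

6. For a word $\mathbf w$ over $\Sigma$, write $\overline{\mathbf w}$ for its product. Let $\Phi_0$ be the set of $\varphi\in\Phi$ for which there are words over $\Sigma$ satisfying
$$\overline{\mathbf w_\varphi}=\varphi\,\overline{\mathbf w'_\varphi}.$$
Fix such words. By appending the same letters to both, arrange that all $\mathbf w_\varphi$ have the same length $m\ge1$. Let $b>0$ be a lower bound for the probabilities of the words $\mathbf w_\varphi$. Let $K'$ bound the sum of $|g|$ over the letters of any $\mathbf w_\varphi$ or $\mathbf w'_\varphi$.

In Lemma 7 we will fix a large multiple $L$ of $12M$, with $L>12K+4K'$, and then a large finite set $F_1\subset\Sigma$. Put
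$$B_j=\{g:|g|<jL\},\qquad\tau_j=\min\{k\ge1:Z_k\notin B_j\},\qquad Y_j=Z_{\tau_j}.$$
Then $Y_0=Z_1$. Under $\mathbb P_f$, the sequence $(Y_j)$ is a Markov chain. Its kernel $Q_j(y,\cdot)$ is the law of the first position outside $B_{j+1}$ of the $\mu_f$-walk from $y$, time $0$ included. Finally put
$$t_j=jL+3L/4,\qquad N_0=\frac{L}{6(2K+1)}.$$

### 4.3 Typical paths

For $a\in\Gamma$, let $W_j(a)$ be the set of $y$ with $|y|\le t_j$ that can be reached from $a$ by a path inside $B_{j+1}$ with at most $AL$ steps, all in $F_1$.

An *anchor* for level $j$ is a pair $(i,\psi)$ with $0\le i<AL$ and $\psi\in\Phi$. Its position is $a=Z_{\tau_j+i}\psi$. A time $k\in[\tau_j+i,\tau_{j+1})$ is an *opportunity* for this anchor if
$$|Z_k|\le t_j\quad\text{and}\quad Z_k\varphi\in W_j(a)\text{ for some }\varphi\in\Phi_0.$$
The opportunity is *taken* if the next $m$ steps spell $\mathbf w_\varphi$ for some such $\varphi$. In that case $k+m<\tau_{j+1}$, because $K'<L/4$.

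Fix $n\ge1$. Call a level $j\le n$ *good* if the following hold.

* **(a)** $\tau_{j+1}-\tau_j\le AL$, and all steps between these times lie in $F_1$.
* **(b)** $|Z_k|>t_j$ for all $\tau_{j+1}\le k\le\tau_{n+1}$.
* **(c)** Every anchor for level $j$ with at least $N_0$ opportunities has one that is taken.

Call a path *$n$-typical* if

* $\tau_{n+1}\le AL(n+1)$;
* the average of $U_i$ over the first $AL(n+1)/M$ blocks is at most $1$;
* at most $n/10$ of the levels $j<n$ are not good.

**Lemma 7.** *One can choose $L$, $F_1$ and $\eta\in(0,1/2)$ so that, for $\|f\|\le\eta$ and $n\ge1$,*
$$\mathbb P_f(\text{not }n\text{-typical})\le Ce^{-cn}.$$

*Proof.* First take $f=0$. The first two conditions fail with exponentially small probability, by (12) and Cramér's bound.

Given $\mathcal F_{\tau_j}$, condition (a) fails with probability at most $Ce^{-L}+AL\mu(\Sigma\setminus F_1)$.

For (c), fix an anchor. Select its opportunities greedily, at least $m$ steps apart. These are stopping times. Each is taken with conditional probability at least $b$, and the outcome is known by the next one. If there are at least $N_0$ opportunities, at least $N_0/m$ are selected. So (c) fails with conditional probability at most $AL|\Phi|(1-b)^{N_0/m}$, whatever $F_1$ is.

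For (b), let $N_i'$ be the number of $j<i$ such that $|Z_k|\le t_j$ for some $k\in[\tau_i,\tau_{i+1}]$. Since $|Y_i|\ge iL$, (12) gives
$$\mathbb P(N_i'\ge d\mid\mathcal F_{\tau_i})\le Ce^{-s(d-3/4)L}\qquad(d\ge1).$$

Let $N_i$ be $N_i'$ plus the indicator that (a) or (c) fails at level $i$. It is $\mathcal F_{\tau_{i+1}}$-measurable. The number of levels $j<n$ that are not good is at most $\sum_{i\le n}N_i$. Choose $L$ large, and then $F_1$ large, so that $\mathbb E[e^{10N_i}\mid\mathcal F_{\tau_i}]\le2$ for all $i$. Then
$$\mathbb P\Big(\sum_{i\le n}N_i>n/10\Big)\le2^{n+1}e^{-n}.$$

Being $n$-typical depends only on the first $AL(n+1)$ steps. So passing from $\mathbb P$ to $\mathbb P_f$ multiplies the probability of failure by at most $(1+\eta)^{AL(n+1)}$. Take $\eta$ small. ∎

### 4.4 Exchanging two paths

**Lemma 8.** *There is $\beta>0$ with the following property. Let $Z,Z'$ be $n$-typical paths with $Y_{n+1}=Y'_{n+1}$, and let $\|f\|\le\eta$. Then for at least $n/2$ levels $j<n$, the four numbers*
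$$Q_j(Y_j,Y_{j+1}),\quad Q_j(Y'_j,Y'_{j+1}),\quad Q_j(Y'_j,Y_{j+1}),\quad Q_j(Y_j,Y'_{j+1})$$
*are all at least $\beta$.*

*Proof.* Let $z$ be the common exit point. Fix a geodesic $\gamma$ from $o$ to $zo$, and put $\pi=(\cdot|zo)_o$. Stop $Z$ at $\tau_{n+1}$, shortening the last block if necessary.

*Marked integers.* For an integer $0\le r<nL$, consider the first block whose endpoint in $X$ has $\pi>r$. Let $k(r)$ be its starting time. Then $k(r)$ is nondecreasing in $r$, and $\pi(Z_{k(r)}o)\le r$. Call $r$ *marked* if this block is tame and its endpoint has $\pi\ge r+R$.

If $r$ is marked, Lemma 1(b) shows that $\gamma(r)$ and $\gamma(r+R)$ are both within $D$ of $Z_{k(r)}V$. In particular,
$$\big||Z_{k(r)}|-r\big|\le K.\tag{13}$$
Since $\pi$ is 1-Lipschitz, block $i$ accounts for at most $R+U_i$ unmarked integers. So the number of unmarked integers is at most
$$(R+1)AL(n+1)/M\le nL/100.$$

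Define $k'(r)$ and marking in the same way for $Z'$. Suppose $r$ is marked for both paths. Then $Z_{k(r)}^{-1}Z'_{k'(r)}\in\Phi$, by the definition of $\Phi$. Both paths continue to $z$, so in fact
$$Z_{k(r)}^{-1}Z'_{k'(r)}\in\Phi_0.\tag{14}$$

*Choosing the levels.* The *core* of level $j$ is the set of the $L/3$ integers in $[jL+L/3,\,jL+2L/3)$. At most $nL/50$ integers fail to be marked for both paths. So at most $6n/50$ cores contain fewer than $L/6$ integers marked for both. At most $n/5$ levels fail to be good for both. Hence at least $n/2$ levels $j<n$ are good for both paths and have at least $L/6$ core integers marked for both.

Fix such a level $j$, and let $I$ be this set of core integers. For $r\in I$, (13) gives $jL+L/4\le|Z_{k(r)}|\le t_j$. With (b), this gives $\tau_j\le k(r)<\tau_{j+1}$. The same holds for $Z'$.

*Building the crossed path.* Let $r_0=\min I$. By (a) and (14), the pair
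$$\big(k(r_0)-\tau_j,\ Z_{k(r_0)}^{-1}Z'_{k'(r_0)}\big)$$
is an anchor for $Z$. Its position is $a=Z'_{k'(r_0)}$.

For $r\in I$, the path $Z'$ itself shows that $Z'_{k'(r)}\in W_j(a)$. So $k(r)$ is an opportunity, by (14). By (13), at most $2K+1$ values of $r\in I$ give the same time. There are therefore at least $N_0$ opportunities. By (c), one of them is taken, say at time $k$ with the element $\varphi$.

Now concatenate four paths:

1. follow $Z'$ from $Y'_j$ to $a$;
2. go from $a$ to $Z_k\varphi$ as in the definition of $W_j(a)$;
3. spell $\mathbf w'_\varphi$, arriving at $Z_k\overline{\mathbf w_\varphi}=Z_{k+m}$;
4. follow $Z$ to $Y_{j+1}$.

The result stays in $B_{j+1}$ until its last point. Its length is bounded independently of $j$ and $n$, and its steps lie in a fixed finite subset of $\Sigma$. Since $\mu_f\ge\mu/2$, we get $Q_j(Y'_j,Y_{j+1})\ge\beta$ for a constant $\beta>0$.

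The other crossed term is symmetric. The two direct terms are bounded below by (a). ∎

### 4.5 Exponential convergence

Write $H_f$ for entropy under $\mathbb P_f$.

**Proposition 9.** *Uniformly for $\|f\|\le\eta$,*
$$\big|H_f(Z_1\mid Y_n)-\big(H(\mu_f)-h(\mu_f)\big)\big|\le Ce^{-cn}.$$

*Proof. The limit.* Let $\mathcal G_n$ be generated by $(Z_{\tau_n+k})_{k\ge0}$. These $\sigma$-fields decrease and contain $\mathcal I$. Deleting the first position $Z_1$ of a path does not change $(Z_{\tau_n+k})_{k\ge0}$ once $nL>|Z_1|$. So their intersection is $\mathcal I$. The strong Markov property, reverse martingale convergence and (K2) give
$$H_f(Z_1\mid Y_n)=H_f(Z_1\mid\mathcal G_n)\to H(\mu_f)-h(\mu_f).$$

*A total variation bound.* Let $p(a,y,z)$ be the law of $(Y_0,Y_n,Y_{n+1})$. We also write $p$ for its marginals and conditionals. Put $q(a,y,z)=p(a,z)p(y,z)/p(z)$. We claim that
$$\|p-q\|_1\le Ce^{-cn}.\tag{15}$$

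For a kernel $Q$, define kernels on ordered pairs by
$$Q^\pm\big((y,y'),(w,w')\big)=\tfrac12\big[Q(y,w)Q(y',w')\pm Q(y,w')Q(y',w)\big].$$
The Cauchy–Binet identity gives $(QQ')^-=Q^-Q'^-$. Write $|Q_j^-|=\theta_jQ_j^+$, with $\theta_j=0$ where $Q_j^+=0$. Then $0\le\theta_j\le1$, and $\theta_j$ is unchanged by swapping the entries of either pair. If the four values of $Q_j$ involved are at least $\beta$, then $\theta_j\le1-\beta^2$.

Put $T=Q_0\cdots Q_{n-1}$. Expanding the marginals gives
$$p(z)\,(p-q)(a,y,z)=2\sum_{a',y'}\mu_f(a)\mu_f(a')\,T^-\big((a,a'),(y,y')\big)\,Q_n(y,z)Q_n(y',z).$$
Let $\Psi(y,y')=\sum_zQ_n(y,z)Q_n(y',z)/p(z)$. Then
$$\|p-q\|_1\le2\,(\mu_f\otimes\mu_f)(\theta_0Q_0^+)\cdots(\theta_{n-1}Q_{n-1}^+)\Psi.$$

The function $\Psi$ is symmetric. On symmetric functions, $\theta_jQ_j^+$ acts as $\theta_j(Q_j\otimes Q_j)$, and it produces symmetric functions. So the right side equals
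$$2\,\widetilde{\mathbb E}\prod_{j<n}\theta_j\big((Y_j,Y'_j),(Y_{j+1},Y'_{j+1})\big).$$
Here $Z,Z'$ are $\mu_f$-walks that have the same value of $Y_{n+1}$ and are conditionally independent given that value. Each has law $\mathbb P_f$. Lemmas 7 and 8 bound the expectation by $(1-\beta^2)^{n/2}+Ce^{-cn}$. This proves (15).

*From total variation to entropy.* Put $\rho=p/q=p(a\mid y)/p(a\mid z)$. Then
$$0\le H_f(Z_1\mid Y_{n+1})-H_f(Z_1\mid Y_n)=\mathbb E_p\log\rho.$$
For $\rho\ge1$ we have $\log\rho\le(1+\log\rho)(1-1/\rho)$. Also $\mathbb E_p(1-1/\rho)^+\le\|p-q\|_1$. So Cauchy–Schwarz gives
$$\mathbb E_p\log\rho\le\|1+\log^+\rho\|_{L^2(p)}\,\|p-q\|_1^{1/2}.$$

Put $\xi=\mu_f(a)/p(a\mid z)$. Then $\mathbb E_p\xi\le1$ and $\log^+\rho\le-\log\mu_f(a)+\log^+\xi$. Since $(\log^+\xi)^2\le\xi$ and $\sum\mu\log^2\mu<\infty$, the $L^2$ norm is bounded uniformly. The increments therefore decay exponentially, and summing them proves the proposition. ∎

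### 4.6 From exponential convergence to Gevrey regularity

The last step is an approximation argument in the style of Bernstein.

Let $\Omega_n=\{\tau_n>ALn\}$. By Lemma 7, $\mathbb P_f(\Omega_n)\le Ce^{-cn}$. Let $\tilde Y_n$ equal $Y_n$ off $\Omega_n$, and an extra symbol on $\Omega_n$. Put $J_n(f)=H_f(Z_1\mid\tilde Y_n)$. We have
$$0\le H_f(Z_1\mid Y_n)-H_f(Z_1\mid Y_n,1_{\Omega_n})\le H_f(1_{\Omega_n}),$$
$$0\le J_n(f)-H_f(Z_1\mid Y_n,1_{\Omega_n})\le\mathbb E_f[-1_{\Omega_n}\log\mu_f(Z_1)]\le C\,\mathbb P_f(\Omega_n)^{1/2}.$$
So Proposition 9 gives
$$|J_n(f)-H(\mu_f)+h(\mu_f)|\le Ce^{-cn}\qquad(\|f\|\le\eta).\tag{16}$$

The joint law of $(Z_1,\tilde Y_n)$ is polynomial in $f$:
$$p_f(a,y)=\mathbb E\Big[1_{\{Z_1=a,\ \tilde Y_n=y\}}\prod_{i\le ALn}(1+f(g_i))\Big].$$
Let $f$ be real with $\|f\|\le\eta$. Let $v$ lie in the complexification of $E_\mu$, with $\|v\|<1/(10ALn)$. Replacing $f$ by $f+v$ multiplies each product by a number within $e^{1/5}-1<1/4$ of $1$. Hence the ratios $p_{f+v}(a,y)/p_f(a,y)$ and $p_{f+v}(y)/p_f(y)$ are within $1/4$ of $1$. Using principal logarithms, the series
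$$J_n(f+v)=-\sum_{a,y}p_{f+v}(a,y)\log\frac{p_{f+v}(a,y)}{p_{f+v}(y)}$$
is therefore holomorphic in $v$ and bounded by $\frac54(H(\mu_f)+1)\le C$.

Now let $\|f\|<\eta/2$, and let $v\in E_\mu$ have norm $1$. The function
$$\zeta\mapsto(J_{n+1}-J_n)(f+\zeta v)$$
is holomorphic and bounded by $C$ on a disc $|\zeta|<c_1/n$. By (16), it is at most $Ce^{-cn}$ in modulus on the real diameter. Apply the two-constants theorem to each half-disc. The function is then at most $Ce^{-c_2n}$ in modulus for $|\zeta|\le c_1/(2n)$, with $c_2>0$ independent of $n,f,v$.

Cauchy's estimate bounds its $k$-th derivative at $0$. Polarization costs a factor of at most $k^k/k!\le e^k$. Thus
$$\|(J_{n+1}-J_n)^{(k)}(f)\|\le C^{k+1}k!\,n^ke^{-c_2n}.$$
Since $\sum_nn^ke^{-c_2n}\le C^{k+1}k!$, the series
$$H(\mu_f)-h(\mu_f)=J_1(f)+\sum_{n\ge1}(J_{n+1}-J_n)(f)$$
converges uniformly with all its derivatives. Its $k$-th derivative is bounded by $C^{k+1}(k!)^2$. Finally, $f\mapsto H(\mu_f)$ is analytic for $\|f\|<1$. This proves Theorem B. ∎

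## 5. Proof of Theorem C

For $0<q<1$, put
$$\Psi_q(t)=\sum_{n\ge1}q^n\psi(nt),\qquad\psi(t)=\cosh t\,\log\cosh t.$$
Each derivative of $\psi$ is $O(e^{2|t|})$ on $\mathbb R$. So $\Psi_q$ is smooth near $0$, and $\Psi_q^{(k)}(0)=\psi^{(k)}(0)\sum_nq^nn^k$.

The Taylor series of $\psi$ has radius $\pi/2<2$, and $\sum_nq^nn^k\ge q^kk!$ for $k\ge1$. Hence $|\Psi_q^{(k)}(0)|\ge(q/2)^k(k!)^2$ for infinitely many $k$. Gevrey functions of a given order $s\ge1$ form an algebra containing the analytic functions. So:

> **(∗)** If $u,v$ are analytic at $0$ and $v(0)\ne0$, then $u+v\Psi_q$ is not Gevrey of any order $s<2$ near $0$.

### Part 1

Let $F_2=\langle a,b\rangle$. For the simple random walk, $G(g)=\frac32\,3^{-|g|}$. We prescribe the hitting probabilities first and then recover the measure.

*The measures.* For small $t$, define $f_t:\mathbb Z\to\mathbb R$ by $f_t(0)=1$ and
$$f_t(j)=A(t)\,3^{-|j|}\cosh(jt)\quad(j\ne0),\qquad A(t)^{-1}=\sum_{j\ne0}3^{-|j|}\cosh(jt).$$
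Then $\sum_jf_t(j)=2$, $A(0)=1$, and $A(t)<1$ for real $t\ne0$.

Since $\alpha<\log3$, the curve $t\mapsto f_t$ is analytic near $0$ in the convolution algebra $\ell^1(\mathbb Z,e^{\alpha|j|})$. The element $f_0$ has inverse $\frac54\delta_0-\frac38(\delta_1+\delta_{-1})$. So the inverse $k_t$ of $f_t$ exists and is analytic near $0$. It is even, and $\sum_jk_t(j)=1/2$.

We claim that $k_t(j)\le0$ for $j\ne0$. For real $t\ne0$, the Fourier transform of $f_t$, written in the variable $x=\cos\theta$, has the form
$$\hat f(x)=1-A(t)+\frac{\beta_1}{c_1-x}+\frac{\beta_2}{c_2-x},\qquad1<c_1<c_2,\quad\beta_1,\beta_2>0.$$
It has zeros $x_1\in(c_1,c_2)$ and $x_2>c_2$, and its derivative is positive at both. Hence
$$\frac1{\hat f(x)}=\frac1{1-A(t)}-\sum_{i=1,2}\frac{1}{\hat f'(x_i)\,(x_i-x)}.$$
The functions $1/(x_i-\cos\theta)$ have positive Fourier coefficients, which proves the claim.

Put $c(t)=1/(2k_t(0)-1)$. Define
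$$\mu_t(a^j)=\mu_t(b^j)=-c(t)k_t(j)\quad(j\ne0),$$
and $\mu_t=0$ elsewhere. This is an analytic curve in $\mathcal P(\alpha)$ of symmetric admissible probability measures, and $\mu_0$ is the simple random walk. We now drop $t$ from $f_t$, $k_t$ and $c(t)$.

*Hitting probabilities.* For a reduced word $w$ with syllable exponents $j_1,\dots,j_r$, put $F(w)=\prod_if(j_i)$. Let $f^a,k^a$ be the copies of $f,k$ on $\langle a\rangle$. Let $F^{(a)}$ be the restriction of $F$ to words not beginning with $a^{\pm1}$, including $e$. Use the same notation for $b$.

Then $F=f^a*F^{(a)}$, so $k^a*F=F^{(a)}$. Since $\delta_e-\mu_t=c\,(k^a+k^b-\delta_e)$, we get
$$(\delta_e-\mu_t)*F=c\,(F^{(a)}+F^{(b)}-F)=c\,\delta_e.$$
For small $t$ we have $F(w)\le2^{-|w|}$. So $F=F_{\mu_t}$ by (1).

*Entropy.* As in Lemma 6, the walk converges to an infinite reduced word. By symmetry, that word begins with $b^{\pm1}$ with probability $1/2$. For it to begin with $a^ib^{\pm1}$, the walk must visit $a^i$. So this event has probability $f(i)/2$, and these probabilities sum to $1$.

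Put $\chi=-\log f$, a Lipschitz function on $\mathbb Z$ with $\chi(0)=0$. If a word has initial $a$-exponent $i$, multiplying it on the left by $a^j$ changes $-\log F$ by $\chi(i+j)-\chi(i)$. By (K1), dominated convergence and symmetry,
$$h(\mu_t)=2\sum_{j\neq0}\big(-c\,k(j)\big)\sum_i\frac{f(i)}2\big(\chi(i+j)-\chi(i)\big)=\frac c2\sum_if(i)\chi(i).$$
The last equality uses $k*f=\delta_0$ and $\sum k=1/2$.

Expanding $\chi$ shows that $h(\mu_t)$ is an analytic function minus $c(t)A(t)\Psi_{1/3}(t)$. Now apply (∗). ∎

### Part 2

The mechanism is a competition between two long factorizations of the same element. It is the one behind Han and Marcus's examples of non-analytic entropy for hidden Markov chains [HM].

In $F_4=\langle a,b,c,d\rangle$, put $b'=ba$, $c'=a^{-1}ca$ and $d'=a^{-1}d$. Let $F=\{b,c,d,b',c',d'\}$. Note that $bc^nd=b'c'^nd'$.

A word of length $N$ over $F$ consists of letters $x_i\in\{b,c,d\}$ and indicators $\epsilon_i\in\{0,1\}$ recording the primes. Its product has the reduced form $a^{m_0}x_1a^{m_1}\cdots x_Na^{m_N}$, where
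$$m_i=\epsilon_i1_{x_i\ne d}-\epsilon_{i+1}1_{x_{i+1}\ne b}$$
and undefined terms are zero. So knowing the product is the same as knowing $(x_i)$ and $(m_i)$.

Link $i$ to $i+1$ when $x_i\ne d$ and $x_{i+1}\ne b$. Two patterns $\epsilon,\epsilon'$ give the same $(m_i)$ exactly when the following holds: $\epsilon-\epsilon'$ is constant on each maximal linked run, and vanishes on it unless the run begins with $b$ and ends with $d$.

Therefore the only ambiguity is to exchange occurrences of $bc^nd$ and $b'c'^nd'$, for $n\ge0$. These occurrences are disjoint. Given the product, the choices between the two forms are independent. If $p_n,p_n'$ are the probabilities of the two words, it follows that
$$h(\mu)=H(\mu)-\sum_{n\ge0}\big[(p_n+p'_n)\log(p_n+p'_n)-p_n\log p_n-p'_n\log p'_n\big].$$

Take $\mu_t(c)=e^t/6$ and $\mu_t(c')=e^{-t}/6$. Give each of the other four elements mass $m(t)=(3-\cosh t)/12$. Then
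$$h(\mu_t)=H(\mu_t)-2m(t)^2\sum_{n\ge0}6^{-n}\big[\cosh(nt)\log(2\cosh nt)-nt\sinh(nt)\big].$$
This is an analytic function minus $2m(t)^2\Psi_{1/6}(t)$. Gevrey classes are stable under composition with analytic maps, so (∗) completes the proof. ∎

## 6. Proof of Proposition D

We follow [G17, §3], with two changes. Lemma 6 supplies the contraction estimate, and we use a minimal set for the semigroup generated by $\operatorname{supp}\mu$ rather than for $\Gamma$.

Let $\partial_B\Gamma$ be the compact space of horofunctions $h_\xi$, that is, pointwise limits of $d(y,\cdot)-|y|$ as $y\to\infty$. The function $\sigma(g,\xi)=h_\xi(g^{-1})$ is a cocycle. Put $d_B(\xi,\xi')=e^{-n}$, where $n$ is the largest radius such that $h_\xi=h_{\xi'}$ on $B(e,n)$.

We always have $d_B(g\xi,g\xi')\le e^{|g|}d_B(\xi,\xi')$. Gouëzel's purely geometric Lemma 3.4 gives a constant $C_1$ such that
$$d_B(\xi,\xi')\le e^{-|g|-C_1}\quad\Longrightarrow\quad d_B(g\xi,g\xi')\le e^{C_1-\sigma(g,\xi)}d_B(\xi,\xi').$$

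Let $\mu\in\mathcal P(\alpha)$. Apply Lemma 6 to the reflected measure $g\mapsto\mu(g^{-1})$ and pass to horofunctions. For a small $s\in(0,\alpha)$ we obtain, uniformly in $\xi$,
$$\sum_g\mu^{*k}(g)e^{-s\sigma(g,\xi)}\le Ce^{-ck},\qquad\frac1k\sum_g\mu^{*k}(g)\sigma(g,\xi)\to\ell(\mu).\tag{17}$$

Let $\Omega\subset\partial_B\Gamma$ be minimal among nonempty closed sets satisfying $g\Omega\subset\Omega$ for all $g\in\operatorname{supp}\mu$. On $s$-Hölder functions on $\Omega$, define
$$L_fu(\xi)=\sum_g\mu_f(g)u(g\xi).$$
The map $f\mapsto L_f$ is bounded and affine.

Choose $k$ with $Ce^{sC_1-ck}\le1/4$. Then choose $N$ with $\sum_{|g|>N-C_1}\mu^{*k}(g)e^{s|g|}\le1/4$. Treating pairs at distance at most $e^{-N}$ and the other pairs separately, we get for the Hölder seminorm
$$|L_0^ku|_s\le\tfrac12|u|_s+2e^{sN}\|u\|_\infty.$$
So the iterates of $L_0$ are bounded. By Hennion's theorem [He], its essential spectral radius is less than $1$.

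A real fixed function of $L_0$ attains its maximum on a closed invariant set, so it is constant by minimality. Hence $1$ is a simple isolated eigenvalue. Since $L_f1=1$, perturbation theory gives a spectral projection $\Pi_f$ onto the constants that is analytic for small $f$.

By compactness, there is a $\mu_f$-stationary probability measure $\nu_f$ on $\Omega$. Simplicity of the eigenvalue gives $\Pi_fu=\int u\,d\nu_f$. Stationarity, the cocycle identity and the second part of (17), applied to $\mu_f$, give
$$\ell(\mu_f)=\Pi_f\Big(\sum_g\mu_f(g)\,\sigma(g,\cdot)\Big).$$
The Hölder norm of $\sigma(g,\cdot)$ is at most $3|g|e^{s|g|}$. So the sum converges in norm and is a bounded affine function of $f$. Thus $\ell(\mu_f)$ is analytic. ∎
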